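\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rw}{\operatorname{rw}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{A polylogarithmic bound for the affine plank problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 52A40; Secondary 52C17}

\begin{document}

\begin{abstract}
Bang's \emph{affine plank conjecture} from 1951 predicts that planks covering a convex body in $\R^d$ have total relative width at least one.
We show that this total is at least $c/(\log d)^{14}$, where $c>0$ is an absolute constant.
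The previous record, due to Bakaev and Yehudayoff, was $2/(1+\sqrt d)$.
\end{abstract}

\maketitle

\section*{Introduction}

Can many planks cover a convex body more economically than a single one?
The question goes back to Tarski \cite{tarski}. When the cost of a plank is its ordinary width, Bang \cite{bang} showed that they cannot.

A \emph{plank} with unit normal $u$ and width $w$ consists of the points on or between two hyperplanes that are orthogonal to $u$ and at distance $w$ from each other.
By a \emph{convex body} we mean a compact convex set $K\subset\R^d$ that has interior points. For a unit vector $u$, put
\[
w_K(u)=\max_{x,y\in K}\langle x-y,u\rangle .
\]

\begin{theorem}[Bang]
Every finite family of planks that covers a convex body $K$ has total width at least $\min_u w_K(u)$.
\end{theorem}

Bang went on to propose a version that does not depend on the Euclidean structure.
For a plank $P$ with unit normal $u$ and width $w$, call
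\[
\rw_K(P):=\frac{w}{w_K(u)}
\]
its \emph{relative width}.

\begin{conjecture}[Affine plank conjecture]\label{conj}
Every finite family of planks that covers a convex body $K$ has total relative width at least one.
\end{conjecture}

Ball \cite{ball} settled the case of centrally symmetric $K$, and Akopyan and Polyanskii \cite{AP} recently gave a short proof of his theorem.
Ambrus \cite{ambrus} reduced the general case to simplices.
The survey \cite{verreault} describes other special cases and related questions.

For arbitrary bodies, the known lower bounds decay like a power of the dimension.
Ball's theorem, applied to a symmetric body inscribed in $K$, gives $2/(1+d)$; see \cite{CM}.
Bakaev and Yehudayoff \cite{BY} raised this to $2/(1+\sqrt d)$ by using Bang's argument after putting $K-K$ in John's position.
In Theorem~\ref{th:main} we obtain the bound $c/(\log d)^{14}$.
This is an improvement only when $d$ is large, and we have not optimized the exponent.
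We do not prove Conjecture~\ref{conj}, nor a lower bound that is independent of $d$.

The proof uses neither Bang's theorem nor Ball's, but it borrows several ideas.
Maximizing a product of linear forms is a known approach to plank problems \cite{ortega,zhao,GKP}.
Our estimate for such a product along a line is a truncated form of the Poisson integral estimate behind Harris's $n\log n$ Markov inequality \cite{harris}.
We also use iterative reweighting as in \cite{clarkson}, a penalty for movement as in \cite{ekeland}, and a random walk that repairs one violated constraint at a time as in \cite{MT}.
Lemma~\ref{lem:halving} combines random halving (compare \cite{talagrand}) with Maurey's empirical method (compare \cite{HR}).

\section*{The lower bound}

Logarithms are natural, and $C$ denotes an absolute constant whose value may change from line to line.
We start by recording how much room a convex body has for two-sided movement.

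\begin{lemma}\label{lem:box}
Let $B$ be a convex body, let $y_1,\dots,y_n\in B-B$, and let $R_1,\dots,R_n\ge0$ have sum at most $1/2$.
There is a point $o$ such that $o+\sum_j\lambda_jy_j\in B$ whenever $|\lambda_j|\le R_j$ for all $j$.
\end{lemma}

\begin{proof}
Write $y_j=p_j-p_j'$ with $p_j,p_j'\in B$, take any $p\in B$, and set $o=\sum_jR_j(p_j+p_j')+(1-2\sum_jR_j)p$.
Then $o+\sum_j\lambda_jy_j$ is a convex combination of points of $B$.
\end{proof}

Let the planks $P_1,\dots,P_m$ cover a convex body $K\subset\R^d$.
Trim each plank so that it lies between the two supporting hyperplanes of $K$ parallel to it, and discard those that become empty or have width zero.
The remaining planks still cover $K$, since their union is closed and contains a dense subset of $K$.
So we may assume that this has been done. Put
\[
\omega_k:=\rw_K(P_k)>0,\qquad \omega:=\sum_k\omega_k .
\]
Let $\|\cdot\|$ be the norm with unit ball $D:=K-K$, and let $\|\cdot\|_*$ be the dual norm, so that $\|u\|_*=w_K(u)$ for unit vectors $u$.
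Then
\[
P_k=\{x:|f_k(x)|\le\omega_k/2\},
\]
where $f_k$ is an affine function whose gradient $a_k$ has $\|a_k\|_*=1$, and $|f_k|\le1$ on $K$.
Choose $v_k\in D$ with $\langle a_k,v_k\rangle=1$, and put $b_{kj}:=|\langle a_k,v_j\rangle|$.

By Auerbach's lemma, there are dual bases $e_1,\dots,e_d$ and $e_1^*,\dots,e_d^*$ with $\|e_i\|=\|e_i^*\|_*=1$. Consequently,
\begin{equation}\label{eq:auerbach}
\|v\|\le\sum_i|\langle e_i^*,v\rangle|,\qquad \|a\|_*\le\sum_i|\langle a,e_i\rangle| .
\end{equation}
Points of $D$ have coordinates in $[-1,1]$ in the basis $(e_i)$, so Lemma~\ref{lem:box} gives a point $o$ with $o+\frac1{2d}D\subseteq K$.
The body $M:=\frac12(K+o)$ therefore satisfies
\begin{equation}\label{eq:inner}
M+\tfrac1{4d}D\subseteq K,\qquad M-M=\tfrac12D .
\end{equation}

The proof plays two lemmas against each other.
The first says that near every point of $M$ there is a cluster of planks that is not too small.

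\begin{lemma}\label{lem:cluster}
There is an absolute constant $C_0\ge1$ such that for every $x\in M$ some $z\in[0,1]^m$ satisfies
\[
\sum_k\omega_kz_k\ge\frac1{4C_0^2d^3}
\qquad\text{and}\qquad
z_k|f_k(x)|\le C_0\sum_j\omega_jz_jb_{kj}\quad\text{for all }k.
\]
\end{lemma}

The second lemma does not refer to a covering. It finds a point near which given hyperplanes are sparse in given directions.

\begin{lemma}\label{lem:weights}
There is an absolute constant $C_1$ with the following property.
Let $n=2^\ell$ for an integer $\ell\ge10$, and let $\Lambda:=C_1\ell^{14}$.
Let $B$ be a convex body, let $y_1,\dots,y_n\in B-B$, and let $h_1,\dots,h_n$ be affine functions with $|h_k|\le1$ on $B$.
Put $r_k(x):=\max\{|h_k(x)|,1/n\}$.
Then there are $x\in B$ and weights $\theta_1,\dots,\theta_n\ge1$ of sum at most $2n$ such that
\begin{equation}\label{eq:weights}
\sum_{k=1}^n\theta_k\frac{|\langle\nabla h_k,y_j\rangle|}{r_k(x)}\le\Lambda n\,\theta_j\qquad\text{for all }j.
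\end{equation}
\end{lemma}

We postpone both proofs and first deduce the main result.

\begin{theorem}\label{th:main}
There is an absolute constant $c>0$ such that, for all $d\ge2$, any planks $P_1,\dots,P_m$ covering a convex body $K\subset\R^d$ satisfy
\[
\sum_{k=1}^m\rw_K(P_k)\ge\frac{c}{(\log d)^{14}} .
\]
\end{theorem}

\begin{proof}
Replacing $K$ by $K\times[0,1]^{d'}$ and $P_k$ by $P_k\times\R^{d'}$ preserves relative widths.
We may thus assume that $d$ exceeds a large absolute constant. We may also assume that $\omega\le1$.
Put $\delta:=d^{-6}$, choose $n=2^\ell$ with $2d^{14}\le n<4d^{14}$, and put $N:=n/2$.

We first pass to a sample of $N$ planks.
Take a $\delta$-net $X$ of $M$ in the norm $\|\cdot\|$, and a $\delta$-net $Y$ of the dual unit ball in the norm $\|\cdot\|_*$, each with at most $(3/\delta)^d$ points.
For $x\in X$, let $z^x$ be given by Lemma~\ref{lem:cluster}.
Draw independent indices $k(1),\dots,k(N)$, each equal to $k$ with probability $\omega_k/\omega$.
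Consider the $[0,1]$-valued functions
\[
j\mapsto z_j^x\qquad\text{and}\qquad j\mapsto z_j^x|\langle a,v_j\rangle|\qquad(x\in X,\ a\in Y).
\]
By Hoeffding's inequality, the sample mean of one such function is below its expectation by more than $\delta$ with probability at most $e^{-2N\delta^2}\le e^{-2d^2}$.
There are at most $2(3d^6)^{2d}$ functions, so we can fix a sample for which this never happens.
Approximating $a_k$ by a point of $Y$ and using Lemma~\ref{lem:cluster}, we get for all $x\in X$ and all $k$ that
\begin{align}
z_k^x|f_k(x)|&\le\frac{C_0\omega}N\sum_{t=1}^Nz^x_{k(t)}b_{k,k(t)}+3C_0\delta,\label{eq:sample1}\\
\frac1N\sum_{t=1}^Nz^x_{k(t)}&\ge\frac1{4C_0^2d^3}-\delta\ge\frac1{8C_0^2d^3}.\label{eq:sample2}
\end{align}

Apply Lemma~\ref{lem:weights} with $B=M$ and the following data.
For $s\le N$, let $h_s=f_{k(s)}$ and $y_s=v_{k(s)}/2$.
For $s>N$, let $h_s$ be the constant $1$, and let $y_s$ run through $e_1/2,\dots,e_d/2$, each appearing at least $N/(2d)$ times.
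We obtain $x'\in M$ and weights $\theta$. Write $r_s=r_s(x')$. Then
\begin{equation}\label{eq:left}
\sum_{s\le N}\frac{\theta_s\,b_{k(s),k(t)}}{r_s}\le4\Lambda N\theta_t\qquad\text{for all }t\le N.
\end{equation}
For every $i$, some copy of $e_i/2$ has weight at most $8d$.
Adding up \eqref{eq:weights} for these $d$ copies and using \eqref{eq:auerbach} gives
\begin{equation}\label{eq:density}
\sum_{s\le N}\frac{\theta_s}{r_s}\le32\Lambda Nd^2 .
\end{equation}

Choose $x\in X$ with $\|x-x'\|\le\delta$, and write $z=z^x$.
Since $r_s\le|f_{k(s)}(x)|+2\delta$, inequality \eqref{eq:sample1} yields
\[
z_{k(s)}r_s\le\frac{C_0\omega}N\sum_{t\le N}z_{k(t)}b_{k(s),k(t)}+5C_0\delta .
\]
Multiply by $\theta_s/r_s$ and sum over $s\le N$.
By \eqref{eq:left} and \eqref{eq:density}, the number $Z:=\sum_{s\le N}\theta_sz_{k(s)}$ satisfies
\[
Z\le4C_0\omega\Lambda Z+160C_0\delta\Lambda Nd^2 .
\]
By \eqref{eq:sample2}, $Z\ge N/(8C_0^2d^3)$. Dividing by $Z$, we find that
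\[
1\le4C_0\omega\Lambda+1280\,C_0^3\Lambda/d .
\]
As $\Lambda\le C(\log d)^{14}$, the last term is at most $1/2$. Hence $\omega\ge1/(8C_0\Lambda)$.
\end{proof}

\subsection*{A random walk}

To prove Lemma~\ref{lem:cluster}, we try to escape from the planks by steps with a Cauchy distribution.
Such steps never decrease $\log|f_k|$ in expectation, whichever plank they are meant to escape from.

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Let $\xi$ have the density $1/(\pi(1+u^2))$. By the Poisson formula,
\begin{equation}\label{eq:poisson}
\E\log|y+s\xi|=\tfrac12\log(y^2+s^2)\qquad(y\in\R,\ s>0).
\end{equation}
Define $\psi(y)=(y^2-1)/2$ for $|y|\le1$ and $\psi(y)=\log|y|$ for $|y|\ge1$.
Then $\psi(y)\ge\log|y|$, the derivative $\psi'$ is $1$-Lipschitz, and $|\psi'(y)|\le2/(1+|y|)$.
It follows that for $u\geq 0$,
\[
\psi(y+u)+\psi(y-u)-2\psi(y)\le\min\{u^2,4\log(1+u)\}.
\]
The right side is integrable against $du/u^2$ on $(0,\infty)$. So there is an absolute constant $C_0\ge1$ with
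\begin{equation}\label{eq:psi}
\E\psi(y+s\xi)\le\psi(y)+\tfrac14C_0s\qquad(y\in\R,\ s\ge0).
\end{equation}

Fix $x\in M$ and $0<\eta<1$.
By Brouwer's theorem, there is $z\in[0,1]^m$ such that
\[
z_k=\min\Bigl\{1,\ \eta+\frac{s_k}{|f_k(x)|}\Bigr\}\quad\text{for all $k$, where}\quad
s_k:=\sum_j\gamma_jb_{kj},\quad\gamma_j:=C_0\omega_jz_j .
\]
Here the minimum is read as $1$ if $f_k(x)=0$.
In particular, $z_k|f_k(x)|\le s_k+\eta$.
We will prove that $\sum_k\gamma_k\ge1/(4C_0d^3)$. The lemma then follows by taking a limit point of $z$ as $\eta\to0$.
Note that all $\gamma_k$ and $s_k$ are positive, and that
\[
z_k\ge s_k/\rho_k,\qquad\text{where }\rho_k:=\max\{|f_k(x)|,s_k\}.
\]

Let $\xi_j$ and $\xi'_t$ be independent copies of $\xi$. Start a walk at
\[
X_0=x+\sum_j\gamma_j\xi_jv_j .
\]
If $X_t$ lies in no plank, let $X_{t+1}=X_t$.
Otherwise take the first $k$ with $X_t\in P_k$, and make the \emph{$k$-step} $X_{t+1}=X_t+\omega_k\xi_t'v_k$.
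Fix a time $T$, let $N_k$ be the number of $k$-steps among the first $T$ steps, and put $\kappa:=\max_k\omega_k\E N_k/\gamma_k<\infty$.
Applying \eqref{eq:psi} to one increment at a time, we see that every affine function $f$ and every $\rho>0$ satisfy
\begin{equation}\label{eq:upper}
\E\,\psi\Bigl(\frac{f(X_T)}\rho\Bigr)\le\psi\Bigl(\frac{f(x)}\rho\Bigr)+\frac{C_0(1+\kappa)}{4\rho}\sum_j\gamma_j|\langle\nabla f,v_j\rangle| .
\end{equation}

The variable $f_k(X_0)$ is distributed as $f_k(x)+s_k\xi$, so $\E\log|f_k(X_0)|\ge\log\rho_k$ by \eqref{eq:poisson}.
Again by \eqref{eq:poisson}, no step decreases $\log|f_k|$ in conditional expectation.
A $k$-step starts where $|f_k|\le\omega_k/2$, so it gives an increase of at least $\frac12\log5>\frac12$.
Together with \eqref{eq:upper} and $\psi(f_k(x)/\rho_k)\le0$, this shows that
\[
\tfrac12\E N_k\le\E\log\frac{|f_k(X_T)|}{\rho_k}\le\frac{C_0(1+\kappa)s_k}{4\rho_k}\le\tfrac14C_0(1+\kappa)z_k .
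\]
Thus $\kappa\le(1+\kappa)/2$, that is, $\kappa\le1$.

If $X_T$ lies in a plank, then $\sum_kN_k=T$. This has probability at most $T^{-1}\sum_k\gamma_k/\omega_k$.
Otherwise $X_T\notin K$. By \eqref{eq:inner} and \eqref{eq:auerbach}, we then have $|\langle e_i^*,X_T-x\rangle|>1/(4d^2)$ for some $i$.
The function $\psi-\psi(0)$ is non-negative, and it is at least $1/2$ outside $[-1,1]$.
So \eqref{eq:upper}, with $f=\langle e_i^*,\cdot-x\rangle$ and $\rho=1/(4d^2)$, bounds the probability of the last event by $4C_0d^2\sum_j\gamma_j$ for each $i$.
Letting $T\to\infty$, we conclude that $1\le4C_0d^3\sum_j\gamma_j$.
\end{proof}

\subsection*{Halving}

Lemma~\ref{lem:box} allows long two-sided moves in only a few of the directions $y_j$.
The next lemma will select these directions so that they represent all the others.
The selection must work for every sequence $(q^\tau)$ at once, because in the application the sequence depends on the selection.

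\begin{lemma}\label{lem:halving}
Let $n=2^\ell$ with $\ell\ge10$.
Let $H$ be a matrix with entries in $[0,1]$, whose rows and columns are indexed by sets $\A$ and $S$ with $|\A|\le n^5$ and $|S|\le n$.
There is $S'\subseteq S$ with $|S'|\le|S|/2$ such that the following holds for all row vectors $q^1,\dots,q^n\in[0,\infty)^{\A}$.
If $q^0=0$ and
\[
F(j):=\max_\tau\,(q^\tau H)_j,\qquad L:=\sum_{\tau=1}^n\|q^\tau-q^{\tau-1}\|_1,
\]
then
\[
\sum_{j\in S}F(j)\le2\Bigl(1+\frac4\ell\Bigr)\sum_{j\in S'}F(j)+C\ell^6L .
\]
\end{lemma}

\begin{proof}
Put $\varepsilon:=1/\ell$ and $\Gamma:=9\ell^3$.
A \emph{path of length $s$} is a sequence of $s+1$ points of $\Z^{\A}$ that starts at $0$ and in which consecutive points are at $\ell_1$-distance one.
Associate with a path the set $U$ of all $j\in S$ such that $(pH)_j\ge\Gamma$ for some point $p$ of the path.

Put each element of $S$ in $S'$ independently with probability $1/2$. For a fixed $U\subseteq S$,
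\[
\E\exp\bigl(\varepsilon|U|-2\varepsilon(1+\varepsilon)|U\cap S'|\bigr)
=\bigl(e^{-\varepsilon^2}\cosh(\varepsilon+\varepsilon^2)\bigr)^{|U|}\le1 .
\]
Hence the inequality
\begin{equation}\label{eq:paths}
|U|\le2(1+\varepsilon)|U\cap S'|+4\ell^2s
\end{equation}
fails with probability at most $e^{-4\ell s}\le(8n^5)^{-s}$.
There are at most $(2n^5)^s$ paths of length $s$, and the path of length zero has $U=\emptyset$.
So with probability at least $2/3$, inequality \eqref{eq:paths} holds for every $s$ and every path of length $s$.
Also $|S'|\le|S|/2$ with probability at least $1/2$. Fix a set $S'$ with both properties.

Now let $(q^\tau)$ be given, with $L>0$, and let $\mu>0$.
Take independent uniform variables $\chi_\nu\in[0,1)$ for $\nu\in\A$, and round:
\[
p^\tau_\nu:=\bigl\lfloor\Gamma q^\tau_\nu/\mu+\chi_\nu\bigr\rfloor .
\]
Then $p^0=0$ and $\E\,p^\tau=\Gamma q^\tau/\mu$.
As rounding is monotone, the expectation of $\sum_\tau\|p^\tau-p^{\tau-1}\|_1$ is $\Gamma L/\mu$.
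Each $(p^\tau H)_j$ is a sum of independent $[0,1]$-valued variables, some of them constant.
By Chernoff's bounds, for a given pair $(\tau,j)$ the implications
\begin{align*}
(q^\tau H)_j\ge(1+\varepsilon)\mu&\ \Longrightarrow\ (p^\tau H)_j\ge\Gamma,\\
(q^\tau H)_j\le(1-\varepsilon)\mu&\ \Longrightarrow\ (p^\tau H)_j<\Gamma
\end{align*}
fail with probability at most $e^{-\varepsilon^2\Gamma/3}\le n^{-3}$.
By a union bound and Markov's inequality, there is an outcome for which they all hold and $\sum_\tau\|p^\tau-p^{\tau-1}\|_1\le2\Gamma L/\mu$.

Join each $p^{\tau-1}$ to $p^\tau$ by a shortest sequence of unit steps, making the negative steps first.
Every intermediate point is coordinatewise at most $p^{\tau-1}$ or coordinatewise at most $p^\tau$.
Since $H\ge0$, the set $U$ of the resulting path satisfies
\[
\{F\ge(1+\varepsilon)\mu\}\subseteq U\subseteq\{F>(1-\varepsilon)\mu\}.
\]
Therefore \eqref{eq:paths} gives
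\[
|\{j\in S:F(j)\ge(1+\varepsilon)\mu\}|\le2(1+\varepsilon)\,|\{j\in S':F(j)>(1-\varepsilon)\mu\}|+\frac{72\ell^5L}\mu .
\]
Integrate this over $L/n\le\mu\le L$.
The left side vanishes for $\mu>L$ because $F\le L$, and its integral over $0<\mu<L/n$ is at most $L$. We obtain
\[
\frac1{1+\varepsilon}\sum_{j\in S}F(j)\le\frac{2(1+\varepsilon)}{1-\varepsilon}\sum_{j\in S'}F(j)+C\ell^6L .
\]
It remains to note that $(1+\varepsilon)^2/(1-\varepsilon)\le1+4\varepsilon$.
\end{proof}

\subsection*{A local search}

We prove Lemma~\ref{lem:weights} by repeatedly increasing $\prod_kr_k(x)^{\theta_k}$, and raising $\theta_j$ whenever \eqref{eq:weights} fails for $j$.
The analysis uses the following continuous functions of $s\ge0$:
\[
g(s):=(1+s)\log(1+s)+(1-s)\log|1-s|,\qquad G(s):=g(s)+\frac{\log(1+s)}\ell .
\]

\begin{claim}\label{claim:g}
The functions $g$ and $G$ are non-negative and increasing. Moreover:
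\begin{enumerate}
\item[(a)] $\int_{t/2}^t\log|1-u^2\beta^2|\,\frac{t\,du}{u^2}=2g(t\beta/2)-g(t\beta)$ for $t>0$ and $\beta\ge0$;
\item[(b)] $2G(s/2)-G(s)\le2g(s/2)-g(s)+g(s)/\ell$;
\item[(c)] $s/(2\ell)\le G(s)\le3$ for $s\le1$, and $G(n)\le C\ell$;
\item[(d)] $G(se^{1/n^3})-G(s)\le\zeta$ for all $s$, where $\zeta=C_2\ell/n^3$ and $C_2$ is an absolute constant.
\end{enumerate}
\end{claim}

\begin{proof}
We have $g(0)=0$ and $g'(s)=\log\frac{1+s}{|1-s|}\geq 0$.
The derivative of $g(s)/s$ is $-s^{-2}\log|1-s^2|$, which gives (a).
Part (b) says that $2\log(1+s/2)-\log(1+s)\le g(s)$. Both sides vanish at $0$, and their derivatives satisfy
\[
\frac s{(1+s)(2+s)}\le\frac{\min\{s,1\}}{1+s}\le\log\frac{1+s}{\max\{s,1\}}\le g'(s).
\]
The first assertion in (c) follows from $g(1)=2\log2$ and $\log(1+s)\ge s/2$.
Finally, the derivative of $y\mapsto G(e^y)$ is at most $C$ for $|y|\ge1$, and at most $C\log(2/|y|)$ for $|y|\le1$.
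Integrating it gives (d) and the bound on $G(n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
Put $\alpha_{kj}:=|\langle\nabla h_k,y_j\rangle|\le2$ and $t_i:=2^i/(4n\ell^2)$ for $0\le i\le\ell$.
For $x\in B$ and weights $\theta$, let
\[
V(j):=\sum_k\theta_k\frac{\alpha_{kj}}{r_k(x)},\qquad
V_i(j):=\sum_k\theta_k\,G\Bigl(\frac{t_i\alpha_{kj}}{r_k(x)}\Bigr).
\]
Since $t_0\alpha_{kj}/r_k(x)\le1$, Claim~\ref{claim:g}(c) shows that
\begin{equation}\label{eq:bottom}
V(j)\le8n\ell^3\,V_0(j).
\end{equation}

\smallskip\noindent\emph{Choosing the directions.}
Let $\A$ consist of the pairs of integers $(k,\sigma)$ with $1\le k\le n$ and $0\le\sigma\le n^3\ell$.
Define a matrix $H_i$ whose entry in row $(k,\sigma)$ and column $j$ is
\[
\tfrac13G(t_i\alpha_{kj})\quad\text{if }\sigma=0,\qquad
\frac{G(t_i\alpha_{kj}e^{\sigma/n^3})-G(t_i\alpha_{kj}e^{(\sigma-1)/n^3})}{\zeta}\quad\text{if }\sigma\ge1.
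\]
By Claim~\ref{claim:g}, the entries lie in $[0,1]$.
For $x\in B$ and weights $\theta$, define $q(x,\theta)\in[0,\infty)^{\A}$ as follows.
Its coordinate $(k,\sigma)$ is $3\theta_k$ if $\sigma=0$, is $\zeta\theta_k$ if $1\le\sigma\le n^3\log(1/r_k(x))$, and is $0$ otherwise.
The sum over $\sigma$ telescopes, so Claim~\ref{claim:g}(d) gives
\begin{equation}\label{eq:approx}
0\le V_i(j)-\bigl(q(x,\theta)H_i\bigr)_j\le\zeta\sum_k\theta_k .
\end{equation}
Let $S_0=\{1,\dots,n\}$.
For $1\le i\le\ell$, obtain $S_i\subseteq S_{i-1}$ by applying Lemma~\ref{lem:halving} to the columns of $H_{i-1}$ indexed by $S_{i-1}$.
Then $|S_i|\le n/2^i$, so the numbers
\[
R_j:=2\ell\sum_{i\ge1:\ j\in S_i}t_i
\]
have sum at most $1/2$. Let $o$ be the point that Lemma~\ref{lem:box} provides for them.

\smallskip\noindent\emph{The search.}
Start with $x=o$ and all $\theta_k=1$.
For $1\le i\le\ell$ and $j\in S_i$, a \emph{move of type $(i,j)$} replaces $x$ by $x+uy_j$ for some $|u|\le t_i$.
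Let $N_{ij}$ be the number of moves of this type made so far.
The move is \emph{profitable} if
\[
\sum_k\theta_k\Bigl(\Delta_k-\frac{|\Delta_k|}{\ell^2}\Bigr)\ge2^{N_{ij}},
\qquad\text{where }\Delta_k:=\log\frac{r_k(x+uy_j)}{r_k(x)} .
\]
Make profitable moves for as long as there are any. When there are none, call $(x,\theta)$ \emph{stable}.
If a stable pair satisfies \eqref{eq:weights}, stop.
Otherwise choose an index $j$ for which \eqref{eq:weights} fails, increase $\theta_j$ by one, and resume moving.
We follow the search up to its $n$th stable pair at most, so $\sum_k\theta_k\le2n$ throughout.

Consider $\Phi:=\sum_k\theta_k\log(1/r_k(x))$.
While $x\in B$, each logarithm lies in $[0,\ell]$.
So $\Phi$ is non-negative, and its initial value together with all increases caused by raising weights is at most $2n\ell$.
A move decreases $\Phi$ by $\sum_k\theta_k\Delta_k$. Hence, as long as $x$ has stayed in $B$,
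\begin{equation}\label{eq:budget}
\sum_{i,j}(2^{N_{ij}}-1)\le2n\ell
\qquad\text{and}\qquad
\sum_{\text{moves}}\ \sum_k\theta_k|\Delta_k|\le2n\ell^3 .
\end{equation}
The first inequality forces $N_{ij}<2\ell$. By the choice of $o$, the next move again ends in $B$.
By induction, $x$ never leaves $B$, the bounds \eqref{eq:budget} always hold, and the number of moves is finite.

Suppose that the search reaches $n$ stable pairs $(x^1,\theta^1),\dots,(x^n,\theta^n)$ and that all of them violate \eqref{eq:weights}.
Let $V^*(j)$ and $V_i^*(j)$ be the maxima of $V(j)$ and $V_i(j)$ over these pairs.
If an index $j$ is chosen at exactly $p\ge1$ of them, then $\theta_j=p$ at the last one, so $V^*(j)>\Lambda np$. Therefore
\begin{equation}\label{eq:contra}
\sum_jV^*(j)>\Lambda n^2 .
\end{equation}
We show that this is impossible if $C_1$ is large.

\smallskip\noindent\emph{What stability gives.}
Fix a stable pair $(x,\theta)$, an index $1\le i\le\ell$, and $j\in S_i$. Put $\beta_k:=\alpha_{kj}/r_k(x)$.
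For $0<u\le t_i$, let $\Delta_k^\pm$ be the values of $\Delta_k$ for the two moves to $x\pm uy_j$. We claim that
\[
\Delta_k^\pm\le\log(1+t_i\beta_k)\qquad\text{and}\qquad\Delta_k^++\Delta_k^-\ge\log|1-u^2\beta_k^2| .
\]
The first inequality is the triangle inequality.
For the second, the product $r_k(x+uy_j)\,r_k(x-uy_j)$ is at least $|h_k(x)^2-u^2\alpha_{kj}^2|$, which suffices if $|h_k(x)|\ge1/n$.
If $|h_k(x)|<1/n$, the product is at least $\max\{n^{-2},u^2\alpha_{kj}^2-n^{-2}\}\ge|n^{-2}-u^2\alpha_{kj}^2|$, as required.

Neither move is profitable.
Adding the two resulting inequalities and using $|\Delta|=2\max\{\Delta,0\}-\Delta$, we get
\[
\sum_k\theta_k\log|1-u^2\beta_k^2|\le2^{N_{ij}+1}+\frac4{\ell^2}\sum_k\theta_k\log(1+t_i\beta_k).
\]
Integrate against the probability measure $t_i\,du/u^2$ on $[t_i/2,t_i]$. Parts (a) and (b) of Claim~\ref{claim:g} give
\[
2V_{i-1}(j)-V_i(j)\le2^{N_{ij}+1}+\sum_k\theta_k\Bigl(\frac{4\log(1+t_i\beta_k)}{\ell^2}+\frac{g(t_i\beta_k)}\ell\Bigr)
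\le2^{N_{ij}+1}+\frac4\ell V_i(j).
\]
Take maxima over the stable pairs and sum over $j\in S_i$. The counters $N_{ij}$ only grow, so by \eqref{eq:budget},
\begin{equation}\label{eq:stable}
2\sum_{j\in S_i}V_{i-1}^*(j)\le\Bigl(1+\frac4\ell\Bigr)\sum_{j\in S_i}V_i^*(j)+Cn\ell .
\end{equation}

\smallskip\noindent\emph{What halving gives.}
Let $q^\tau:=q(x^\tau,\theta^\tau)$. We estimate the quantity $L$ of Lemma~\ref{lem:halving}.
Each unit of weight, whether initial or added, contributes at most $3+\zeta n^3\ell\le C\ell^2$ to it.
Passing from $x^{\tau-1}$ to $x^\tau$ with the weights $\theta^\tau$ fixed contributes at most
\[
\zeta\sum_k\theta_k^\tau\Bigl(n^3\Bigl|\log\frac{r_k(x^\tau)}{r_k(x^{\tau-1})}\Bigr|+1\Bigr).
\]
By the second inequality in \eqref{eq:budget},
\[
L\le Cn\ell^2+\zeta n^3\cdot2n\ell^3+2\zeta n^2\le Cn\ell^4 .
\]
The error in \eqref{eq:approx} is at most $2n\zeta\le C$. So the choice of $S_i$ guarantees that
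\begin{equation}\label{eq:halved}
\sum_{j\in S_{i-1}}V_{i-1}^*(j)\le2\Bigl(1+\frac4\ell\Bigr)\sum_{j\in S_i}V_{i-1}^*(j)+Cn\ell^{10}.
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Put $W_i:=\sum_{j\in S_i}V_i^*(j)$. By \eqref{eq:stable} and \eqref{eq:halved},
\[
W_{i-1}\le\Bigl(1+\frac4\ell\Bigr)^2W_i+Cn\ell^{10}\qquad(1\le i\le\ell).
\]
Since $|S_\ell|\le1$, we have $W_\ell\le2nG(n)\le Cn\ell$.
As $(1+4/\ell)^{2\ell}\le e^8$, it follows that $W_0\le Cn\ell^{11}$.
Now \eqref{eq:bottom} yields
\[
\sum_jV^*(j)\le Cn^2\ell^{14},
\]
where $C$ does not depend on $C_1$. For $C_1\ge C$, this contradicts \eqref{eq:contra}.
\end{proof}

\begin{remark}
The orthogonal projection onto the span of the normals preserves relative widths.
So for $m\ge2$ planks, Theorem~\ref{th:main} also holds with $\min\{d,m\}$ in place of $d$.
\end{remark}

\begin{remark}
The factor $\ell^{14}$ in Lemma~\ref{lem:weights} cannot be replaced by $o(\ell)$.
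Take $B=[0,1]$, $h_k(x)=x-k/n$, and $y_j=1$.
The left side of \eqref{eq:weights} is then at least a constant times $n\log n$ at every $x\in B$, while some $\theta_j$ is at most $2$.
Sharpening that lemma might therefore lower the exponent in Theorem~\ref{th:main}, but it cannot remove the dependence on $d$.
\end{remark}

\end{document}
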